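\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Normal contractions in Sobolev spaces]{The Beurling--Deny contraction property in $L^p$ for symmetric Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $-L$ generate a symmetric sub-Markovian semigroup, and let $W^{s,p}_L$ be the domain of $L^{s/2}$ in $L^p$. We prove that
$\|L^{1/2}\Phi(u)\|_p\le C_p\|L^{1/2}u\|_p$ for every normal contraction $\Phi$ and every $1<p\le 2$. Nothing is assumed about the underlying space or the heat kernel. More generally, we find all pairs $(s,p)$ for which normal contractions operate on $W^{s,p}_L$ for every $L$, and all pairs for which truncations do. As a corollary, on a complete Riemannian manifold the above inequality holds for a given $p\in(1,\infty)$ if and only if the Riesz transform is bounded on $L^p$.
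\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $\{P_t\}_{t>0}$ be a strongly continuous semigroup of self-adjoint operators on $L^2(X,m)$ with generator $-L$, where $m$ is a $\sigma$-finite measure on a standard Borel space $X$. Our only assumption is the sub-Markov property: $0\le f\le 1$ implies $0\le P_tf\le 1$. It makes $\{P_t\}_{t>0}$ a contraction semigroup on every $L^p$. For $s>0$ and $1<p<\infty$ the Sobolev space $W^{s,p}_L$ consists of the real functions in the domain of $L^{s/2}$ in $L^p$. Its norm is
$$\|u\|_{W^{s,p}_L}=\|u\|_p+\|L^{s/2}u\|_p .$$

A map $\Phi:\mathbb R^d\to\mathbb R^{d'}$ is called a normal contraction if $\Phi(0)=0$ and $|\Phi(y)-\Phi(z)|\le|y-z|$, the norms being Euclidean. We ask when, for all $u$ with components in $W^{s,p}_L$,
\begin{equation}\label{chain}
\Phi(u)\in W^{s,p}_L\quad\text{and}\quad \|L^{s/2}\Phi(u)\|_p\le C\|L^{s/2}u\|_p .
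\end{equation}
For $p=2$ and $s\le1$ this holds with $C=1$. It is the contraction property of Beurling and Deny \cite{BD}, on which the theory of Dirichlet forms is built. For $p\ne2$ the spaces $W^{s,p}_L$ carry the nonlinear potential theory of the semigroup \cite{FK}. There even the stability of $W_L^{s,p}$ under truncations, such as $u\mapsto\min(u_+,1)$, enters as an extra hypothesis, see \cite{JS}. To our knowledge it has remained open for which $(s,p)$ these two properties follow from the sub-Markov property alone.

For the Laplacian on Euclidean space, (\ref{chain}) holds for all normal contractions if $s\le1$ (see \cite{Str1}), and for $\Phi(y)=|y|$ if $s<1+1/p$ (see \cite{BM}, \cite{Os}). Chain rules on Lie groups and manifolds were obtained in \cite{CRT} and \cite{BBR}. The work closest to ours is that of Bernicot, Coulhon and Frey \cite{BCF}, which concerns $s<1$ and strongly local doubling Dirichlet spaces with Gaussian upper bounds. It gives (\ref{chain}) for Lipschitz $\Phi$ if in addition the heat kernel is H\"older continuous, or if gradient bounds and a Poincar\'e inequality hold. Without such additions it requires $\Phi\in C^2$. Some restriction on $(s,p)$ is to be expected in general, since Coulhon and Rogers \cite{CR} found fractals on which $W^{s,p}_L\cap L^\infty$ is not closed under multiplication for many $(s,p)$.

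We answer both questions completely.

\begin{theorem}\label{main}
Assume that either
\begin{itemize}
\item[(i)] $1<p\le2$ and $0<s\le1$, or
\item[(ii)] $2<p<\infty$ and $0<s<2/p$.
\end{itemize}
Then (\ref{chain}) holds for every $L$ and every normal contraction $\Phi:\mathbb R^d\to\mathbb R^{d'}$, with a constant which depends only on $s$ and $p$.
\end{theorem}

When $p<2$, truncations continue to operate beyond the order $s=1$.

\begin{theorem}\label{trunc}
Assume that $1<p<2$ and $0<s<2/p$. Let $\Phi:\mathbb R\to\mathbb R$ be a Lipschitz function such that $\Phi(0)=0$ and $\Phi''$ is a finite measure. Then (\ref{chain}) holds for every $L$, with
$C=C_{s,p}\big(\|\Phi'\|_\infty+|\Phi''|(\mathbb R)\big)$.
\end{theorem}

\begin{theorem}\label{sharp}
There is a complete smooth Riemannian surface whose Laplace--Beltrami operator $\mathcal L\ge0$ has the following property. Whenever $1<p<\infty$, $sp\ge2$ and $(s,p)\ne(1,2)$, there is $u\in W^{s,p}_{\mathcal L}$ such that $|u|\notin W^{s,p}_{\mathcal L}$.
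\end{theorem}

If $s>1$, the normal contraction $\sum_{j\ge2}j^{-2}2^{-j}\sin(2^jy)$ does not operate even on the classical space $W^{s,p}_{-\Delta}(\mathbb R)$, because it does not belong to this space locally. Hence \emph{normal contractions operate on $W^{s,p}_L$ for every $L$ exactly in the cases} (i) \emph{and} (ii). Likewise, \emph{$W^{s,p}_L$ is stable under $u\mapsto|u|$ for every $L$ exactly when $sp<2$ or $(s,p)=(1,2)$.}

The case $s=1$ is tied to the Riesz transform.

\begin{corollary}\label{riesz}
Let $L\ge0$ be the Laplace--Beltrami operator of a complete Riemannian manifold $M$ and let $1<p<\infty$. Then (\ref{chain}) holds with $s=1$, uniformly over the normal contractions $\Phi:\mathbb R\to\mathbb R$, if and only if
\begin{equation}\label{Rp}
\|\nabla u\|_p\le C\|L^{1/2}u\|_p\quad\text{for }u\in C_c^\infty(M).
\end{equation}
\end{corollary}

Coulhon and Duong \cite{CD} conjectured that (\ref{Rp}) always holds for $1<p<2$, and this was proved recently by Chen, Jiang, Li and Li \cite{CJLL}. Thus Theorem \ref{main} contains their $L^p$ bound. The following examples show that it cannot be obtained by comparing $\|L^{1/2}u\|_p$ with $\|\nabla u\|_p$.

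\medskip
\noindent{\bf Example 1.} On Vicsek manifolds the inequality $\|L^{1/2}u\|_p\le C\|\nabla u\|_p$ fails for $1<p<2$, see \cite{CCFR}. Nevertheless (\ref{chain}) holds there for $s=1$ and these $p$.

\noindent{\bf Example 2.} On the discrete cube $\{-1,1\}^n$ the analogue of (\ref{Rp}) has no dimension-free constant for $1<p<2$, see \cite{LP}. The constants in Theorems \ref{main} and \ref{trunc} do not depend on $n$.
\medskip

Our starting point is an idea of Dziuba\'nski and Zienkiewicz \cite[Section 2]{DZ}, see also \cite{Dz}. They bound $(-\Delta)^{1/2}(-\Delta+V)^{-1/2}$ on $L^1$ by showing, through subordination and the perturbation formula, that it differs from the identity by a term of one sign. The integral of that term is then given by conservation of mass. In Section 2 we read this argument as a statement about the map $u\mapsto|u|$.

For Theorem \ref{main}(i) we combine it with the obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS}, which is also the basis of \cite{CJLL}. In those papers the bad part vanishes outside a small set because the gradient is local. Our operator is nonlocal and nonlinear, and it is the $L^1$ argument that controls the tail. For Theorem \ref{trunc} we use the perturbation formula to show that a functional measuring the crossings of a level is superadditive in time. Part (ii) of Theorem \ref{main} needs only standard Littlewood--Paley theory and interpolation.

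Lipschitz functions on Sobolev spaces of fractional order were also studied by Hirsch \cite{H}, whose results may overlap with the case $s<1$ of Theorem \ref{main}. For other uses of the obstacle decomposition see \cite{Ou}.

\section{Boundedness on $L^1$}

We write $\alpha=s/2$. For $0<\alpha<1$ and $u$ in the domain of $L$ we have the subordination formula
\begin{equation}\label{sub}
L^\alpha u=c_\alpha\int_0^\infty(u-P_tu)\frac{dt}{t^{1+\alpha}},\qquad c_\alpha=\frac{\alpha}{\Gamma(1-\alpha)}.
\end{equation}
Put $\|L^\alpha w\|_p=\infty$ if $w\notin W^{s,p}_L$. Since $L^\alpha$ is closed and $L^p$ is reflexive,
\begin{equation}\label{lsc}
\|L^\alpha w\|_p\le\liminf_j\|L^\alpha w_j\|_p\quad\text{whenever } w_j\to w\text{ in }L^p.
\end{equation}

By a Markov operator we mean a self-adjoint operator of the form $Tf(x)=\int f(y)\,T(x,dy)$, where the $T(x,\cdot)$ are probability measures. Such an operator is a contraction on every $L^p$, and it conserves mass: $\int Tf\,dm=\int f\,dm$ if $f\ge0$ or $f\in L^1$.

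\begin{lemma}\label{reduction}
Fix $1<p<\infty$, $0<\alpha<1$, a constant $C$, and a Lipschitz map $\Phi$ with $\Phi(0)=0$. If (\ref{chain}) holds for $L=I-T$, for all spaces $X$ and all Markov operators $T$, then it holds for every $L$.
\end{lemma}

\begin{proof}
First let $T$ be self-adjoint and sub-Markovian, and let $k$ denote multiplication by $1-T1$. Let $\mathbb E$ be the averaging operator on $\{1,\dots,N\}$ and let $e$ be the indicator function of $\{1\}$. Then
$$\widetilde T=T\otimes I+k\otimes\mathbb E=T\otimes(I-\mathbb E)+(T+k)\otimes\mathbb E$$
is a Markov operator on $X\times\{1,\dots,N\}$, with counting measure on the second factor. For $w\in L^p$,
$$(I-\widetilde T)^\alpha(w\otimes e)=(I-T)^\alpha w\otimes e+\big[(I-T-k)^\alpha w-(I-T)^\alpha w\big]\otimes\mathbb Ee .$$
We have $\Phi(u\otimes e)=\Phi(u)\otimes e$ and $\|\mathbb Ee\|_{\ell^p}=N^{1/p-1}$. Letting $N\to\infty$ we obtain (\ref{chain}) for $I-T$.

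For general $L$ take $T=(I+\varepsilon L)^{-1}$. Then $(I-T)^\alpha=\varepsilon^\alpha L^\alpha R_\varepsilon$, where
$$R_\varepsilon=(I+\varepsilon L)^{-\alpha}=\frac1{\Gamma(\alpha)}\int_0^\infty e^{-t}t^{\alpha-1}P_{\varepsilon t}\,dt .$$
The $R_\varepsilon$ are contractions which commute with $L^\alpha$ and tend strongly to $I$ as $\varepsilon\to0$. Hence $\|L^\alpha R_\varepsilon\Phi(u)\|_p\le C\|L^\alpha u\|_p$, and (\ref{lsc}) applies.
\end{proof}

\emph{From now until the end of Section 4 we assume that $L=I-T$ with a Markov operator $T$, and that $0<\alpha<1$.} Then the $P_t$ are Markov operators. By the binomial series,
\begin{equation}\label{AQ}
A:=L^\alpha=I-Q,\qquad Q=\sum_{j\ge1}\Big|\binom{\alpha}{j}\Big|\,T^j,
\end{equation}
and $Q$ is a Markov operator too. If $\alpha\le1/2$, then also $A^2=I-Q'$ with a Markov operator $Q'$, so that
$\|Aw\|_2^2=\frac12\iint|w(x)-w(y)|^2Q'(x,dy)\,dm(x)$. For every normal contraction this gives the Beurling--Deny inequality
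\begin{equation}\label{BD}
\|A\Phi(w)\|_2\le\|Aw\|_2\qquad(\alpha\le1/2).
\end{equation}

Put $\sgn y=y/|y|$ for $y\in\mathbb R^d\setminus\{0\}$, and $\sgn0=0$.

\begin{lemma}\label{L1}
If $v\in L^1(X;\mathbb R^d)$, then $\|A|v|\|_1\le2\|Av\|_1$ and
\begin{equation}\label{tail}
\int_{\{v=0\}}Q|v|\,dm\le\int\sgn v\cdot Av\,dm .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{sub}) we have $A|v|=\sgn v\cdot Av-K$, where
$$K=c_\alpha\int_0^\infty\big(P_t|v|-\sgn v\cdot P_tv\big)\frac{dt}{t^{1+\alpha}}\ge0 .$$
This is Kato's inequality. Conservation of mass gives $\int A|v|\,dm=0$, so $\|K\|_1=\int\sgn v\cdot Av\,dm$. This proves the first claim. The second follows because, by (\ref{AQ}), $K=Q|v|$ on $\{v=0\}$.
\end{proof}

For real $v\in L^p+L^\infty$ and $a\in\mathbb R$ consider the defect in Jensen's inequality,
\begin{equation}\label{delta}
\begin{split}
\delta^a_t(v)&=P_t\big((v-a)_+\big)-(P_tv-a)_+\\
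&=\min\big\{P_t\big((v-a)_+\big),\,P_t\big((a-v)_+\big)\big\}.
\end{split}
\end{equation}
The two expressions agree because $P_tv-a$ is the difference of the two terms in the minimum. The first expression yields the perturbation formula
\begin{equation}\label{pert}
\delta^a_{2t}(v)=P_t\,\delta^a_t(v)+\delta^a_t(P_tv),
\end{equation}
in which all terms are non-negative.

Let us explain the relation to \cite{DZ}. Take two copies of Euclidean space, and let Brownian motion jump from one to the other at rate $V/2$. The resulting operator acts as $-\Delta+V$ on pairs $(g,-g)$ and as $-\Delta$ on pairs $(g,g)$. For $v=(g,-g)$ with $g\ge0$, the first inequality of Lemma \ref{L1} reads $\|(-\Delta)^\alpha g\|_1\le2\|(-\Delta+V)^\alpha g\|_1$. Moreover $2\delta^0_t(v)=e^{t\Delta}g-e^{t(\Delta-V)}g$, and (\ref{pert}) is Duhamel's formula for this difference, split at the middle of the time interval.

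\section{Square functions and crossings}

For a function $F=F_t(x)$ on $(0,\infty)\times X$ and for $u\in L^p$ we set
$$\|F\|_{p,r}=\big\|\,\|F_t(x)\|_{L^r(dt/t)}\big\|_{L^p(dm(x))},\qquad D_tu=t^{-\alpha}(u-P_tu).$$
We shall use Stein's maximal and Littlewood--Paley inequalities for symmetric Markov semigroups (see \cite[Chapters III and IV]{St}, and also \cite{Cow}). For $1<p<\infty$ they state that
\begin{equation}\label{stein}
\|P_tf\|_{p,\infty}+\|tLP_tf\|_{p,q}\le C_p\|f\|_p
\end{equation}
for $q=2$ and $q=\infty$, with $C_p$ depending only on $p$. By H\"older's inequality (\ref{stein}) holds for all $2\le q\le\infty$. By the Marcinkiewicz--Zygmund theorem the bound with $q=2$ also holds for $\mathbb R^d$-valued $f$, uniformly in $d$. The next lemma is a standard consequence.

\begin{lemma}\label{LP}
Let $1<p<\infty$ and $1\le r\le 2$. For real $u,w\in L^p$ we have
\begin{equation}\label{upper}
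\|Du\|_{p,2}+\|Du\|_{p,\infty}\le C\|Au\|_p,
\end{equation}
\begin{equation}\label{lower}
\|Aw\|_p\le C\big(\|F\|_{p,2}+\|F'\|_{p,r}\big)\quad\text{if } |Dw|\le F+F' .
\end{equation}
For $u\in L^p(X;\mathbb R^d)$ we have $C^{-1}\|Au\|_p\le\|Du\|_{p,2}\le C\|Au\|_p$. The constants depend only on $\alpha$ and $p$.
\end{lemma}

\begin{proof}
The function $\kappa(\tau)=(\tau^\alpha-(\tau-1)_+^\alpha)/\Gamma(\alpha+1)$ belongs to $L^1(d\tau/\tau)$. With $c^{-1}=\Gamma(1-\alpha)(1-2^{\alpha-1})$ we have
$$D_t=\int_0^\infty\kappa(\tau)\,(\tau tLP_{\tau t})A\,\frac{d\tau}\tau,\qquad A=c\int_0^\infty(tLP_t)D_t\,\frac{dt}t .$$
On $L^2$ these identities follow from the spectral theorem. They extend to $L^p$, where the integrals converge in norm because $\|LP_t\|_{p\to p}\le C\min(1,1/t)$. The first identity, Minkowski's inequality and (\ref{stein}) give (\ref{upper}). The second gives
$$|\langle Aw,\phi\rangle|\le c\|F\|_{p,2}\|tLP_t\phi\|_{p',2}+c\|F'\|_{p,r}\|tLP_t\phi\|_{p',r'},$$
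and hence (\ref{lower}). The vector-valued statement has the same proof, which then uses only $q=2$.
\end{proof}

The following lemma is the main step towards Theorem \ref{trunc}. It bounds an $L^p$ norm in $t$ by a supremum in $t$.

\begin{lemma}\label{crossing}
Let $1<p<\infty$ and $\alpha p<1$. Then for every real $u\in L^p$ and every $a\in\mathbb R$,
$$\|t^{-\alpha}\delta^a_t(u)\|_{p,p}\le C_{\alpha,p}\|Du\|_{p,\infty}.$$
\end{lemma}

\begin{proof}
For real $v\in L^p+L^\infty$ and $\lambda>0$ let
$\gamma^\lambda_t(v)=\min\{\delta^\lambda_t(v),\delta^{-\lambda}_t(v)\}$.
In analogy with Doob's upcrossing inequality, this quantity measures the crossings of the interval $[-\lambda,\lambda]$. Since $(v+\lambda)_+\ge(v-\lambda)_+$ and $(\lambda-v)_+\ge(-v-\lambda)_+$, formula (\ref{delta}) gives
\begin{equation}\label{gamma}
\gamma^\lambda_t(v)=\min\big\{P_t\big((v-\lambda)_+\big),\,P_t\big((-v-\lambda)_+\big)\big\}.
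\end{equation}
Define
$$B_t(v)=p(p-1)\int_0^\infty\int_X\gamma^\lambda_t(v)\,dm\,\lambda^{p-2}d\lambda .$$
Then $B_t(\theta v)=\theta^pB_t(v)$ for $\theta>0$. We shall repeatedly use the identity
$$p(p-1)\int_0^\infty(y-\lambda)_+\lambda^{p-2}d\lambda=y_+^p .$$
By (\ref{gamma}) and Jensen's inequality, $\gamma_t^\lambda(v)\ge(\delta^0_t(v)-\lambda)_+$. On the other hand, we may bound the minimum in (\ref{gamma}) by either term and use conservation of mass. Therefore
\begin{equation}\label{Bbounds}
\|\delta^0_t(v)\|_p^p\le B_t(v)\le\min\{\|v_+\|_p^p,\|v_-\|_p^p\}.
\end{equation}
The perturbation formula (\ref{pert}) with $a=\pm\lambda$ gives
$\gamma^\lambda_{2t}(v)\ge P_t\gamma^\lambda_t(v)+\gamma^\lambda_t(P_tv)$. Using conservation of mass again, we get
\begin{equation}\label{super}
B_{2t}(v)\ge B_t(v)+B_t(P_tv).
\end{equation}

Now take $v=u-a$. Then $\delta_t^0(v)=\delta_t^a(u)$, and $B_t(v)\le\|u\|_p^p$ by (\ref{Bbounds}). Since $\alpha p<1$, we can fix $\theta\in(0,1)$ such that $b:=1+\theta^p>2^{\alpha p}$. Put
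$$G=\sup_{t>0}|D_tu|,\qquad Z_t=\{(1-\theta)|v|\le t^\alpha G\},\qquad e(t)=\int_{Z_t}|v|^p\,dm .$$
Outside $Z_t$ we have $|v-P_tv|=|u-P_tu|<(1-\theta)|v|$. So there $P_tv$ has the sign of $v$, and $|P_tv|\ge\theta|v|$. It follows that on all of $X$, and for both signs,
$$(\pm\theta v-\lambda)_+\le(\pm P_tv-\lambda)_++\mathbf 1_{Z_t}(|v|-\lambda)_+ .$$
Inserting this into (\ref{gamma}) and integrating, we obtain $\theta^pB_t(v)\le B_t(P_tv)+e(t)$. Together with (\ref{super}) this gives
$$b\,B_t(v)\le B_{2t}(v)+e(t).$$
We iterate this inequality. Since $B_t(v)$ is bounded in $t$ and $b>1$,
\begin{equation}\label{iterate}
B_t(v)\le\sum_{j\ge0}b^{-j-1}e(2^jt).
\end{equation}

A point with $v\neq0$ lies in $Z_t$ only if $G>0$ and $t^\alpha\ge(1-\theta)|v|/G$. Integrating first in $t$, we find
$$\int_0^\infty t^{-\alpha p}e(t)\frac{dt}t\le\frac{\|G\|_p^p}{\alpha p(1-\theta)^p}.$$
Hence (\ref{Bbounds}) and (\ref{iterate}) yield
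\[
\int_0^\infty t^{-\alpha p}\|\delta^a_t(u)\|_p^p\frac{dt}t\le\frac{\|G\|_p^p}{\alpha p(1-\theta)^p(b-2^{\alpha p})}.\qedhere
\]
\end{proof}

For $p>2$ we use instead the standard deviation
$$\sigma_t(u)=\big(P_t|u|^2-|P_tu|^2\big)^{1/2},$$
which at each point is a seminorm in $u$. The next lemma is a semigroup form of one half of Strichartz's characterization \cite{Str1}. Related estimates in Besov norms can be found in \cite{ABC}.

\begin{lemma}\label{variance}
Let $2<p<\infty$ and $\alpha p<1$. Then for $u\in L^p(X;\mathbb R^d)$,
$$\|t^{-\alpha}\sigma_t(u)\|_{p,2}\le C_{\alpha,p}\|Du\|_{p,2}.$$
\end{lemma}

\begin{proof}
For $N\ge0$ define the sublinear operator
$$\mathcal T_NF=\Big(\int_0^\infty\sigma_t(P_{Nt}F_t)^2\frac{dt}t\Big)^{1/2}.$$
We have $\sigma_t(P_{Nt}F_t)^2\le P_{(N+1)t}|F_t|^2$. Thus for $\phi\ge0$,
$$\int(\mathcal T_NF)^2\phi\,dm\le\int\Big(\int_0^\infty|F_t|^2\frac{dt}t\Big)\sup_{\tau>0}P_\tau\phi\,dm .$$
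By (\ref{stein}) and duality, $\|\mathcal T_NF\|_r\le C_r\|F\|_{r,2}$ for $2<r<\infty$. If $N\ge1$, conservation of mass and the spectral theorem give
\begin{equation}\label{decay}
\|\sigma_t(P_{Nt}f)\|_2^2=\|P_{Nt}f\|_2^2-\|P_{(N+1)t}f\|_2^2\le N^{-1}\|f\|_2^2,
\end{equation}
so $\|\mathcal T_NF\|_2\le N^{-1/2}\|F\|_{2,2}$. Fix $\beta\in(\alpha,1/p)$ and define $r\in(p,\infty)$ by $1/p=\beta+(1-2\beta)/r$. The Marcinkiewicz interpolation theorem for functions with values in a Hilbert space yields
\begin{equation}\label{TN}
\|\mathcal T_NF\|_p\le CN^{-\beta}\|F\|_{p,2}\qquad(N\ge1).
\end{equation}

Write
$$u=(u-P_tu)+\sum_{j=0}^{n-1}P_{2^jt}(u-P_{2^jt}u)+P_{2^nt}u .$$
For fixed $t$ we have $\|\sigma_t(P_{2^nt}u)\|_p\to0$ as $n\to\infty$. For $u\in L^2\cap L^\infty$ this follows from (\ref{decay}), and in general it follows by density, since $\|\sigma_t(f)\|_p\le\|f\|_p$. Consequently
$$t^{-\alpha}\sigma_t(u)\le\sigma_t(D_tu)+\sum_{j\ge0}2^{j\alpha}\sigma_t(P_{2^jt}D_{2^jt}u).$$
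We apply the bound for $\mathcal T_0$ to the first term and (\ref{TN}) to the others. The resulting series converges because $\alpha<\beta$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{trunc}}

By Lemma \ref{reduction} it is enough to treat $L=I-T$.

\begin{proof}[Proof of Theorem \ref{main}]
(i) Here $\alpha\le1/2$. The case $p=2$ is (\ref{BD}), so let $1<p<2$ and $u\in L^p(X;\mathbb R^d)$. Fix $\varepsilon>0$ and put $f=(A+\varepsilon)u$.

We first construct the decomposition of \cite{OSS} at a height $\lambda>0$. Since $A$ is bounded, the contraction principle suffices for this. Let $\pi$ be the nearest point projection of $\mathbb R^d$ onto the ball $\{|y|\le\lambda\}$, and let
$$S(y)=y-\pi(y)=(|y|-\lambda)_+\sgn y .$$
The map $S$ is $1$-Lipschitz and $S(f)\in L^1$. Hence $v\mapsto(1+\varepsilon)^{-1}S(f+Qv)$ is a strict contraction of $L^1(X;\mathbb R^d)$. Let $v$ be its fixed point, and set
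$$\Omega=\{v\ne0\},\qquad \mu=\pi(f+Qv),\qquad w=u-v .$$
By (\ref{AQ}),
\begin{equation}\label{obstacle}
\mu=f-(A+\varepsilon)v=(A+\varepsilon)w,\qquad \mu=\lambda\sgn v\ \text{ on }\Omega .
\end{equation}
In particular, on $\Omega$ we have
$$\sgn v\cdot Av\le|f|-\lambda\le(|f|-\lambda/2)_+-\lambda/2 .$$
Therefore (\ref{tail}) gives
\begin{equation}\label{mass}
\frac\lambda2\,m(\Omega)+\int_{X\setminus\Omega}Q|v|\,dm\le I_\lambda:=\int(|f|-\lambda/2)_+\,dm .
\end{equation}

We split $\Phi(u)=\Phi(w)+h$. Outside $\Omega$ we have $|\mu|\le\min(|f|,\lambda)+\min(Q|v|,\lambda)$, and on $\Omega$ we have $|\mu|=\lambda$. So, by (\ref{mass}),
\begin{equation}\label{mu}
\|\mu\|_2^2\le2\lambda I_\lambda+2\int\min(|f|,\lambda)^2\,dm<\infty .
\end{equation}
The inverse of $A+\varepsilon$ is given by the same Neumann series on every $L^q$. Hence $w\in L^2$ by (\ref{obstacle}), and (\ref{BD}) implies
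\begin{equation}\label{good}
\|A\Phi(w)\|_2\le\|Aw\|_2\le\|(A+\varepsilon)w\|_2=\|\mu\|_2 .
\end{equation}
Since $\Phi$ is a contraction, $|h|\le|v|$. Thus $h$ vanishes outside $\Omega$, and
\begin{equation}\label{bad}
|Ah|=|Qh|\le Q|v|\quad\text{on }X\setminus\Omega .
\end{equation}
Combining (\ref{mass})--(\ref{bad}) with Chebyshev's inequality, we get
\begin{equation*}
\begin{split}
m\{|A\Phi(u)|>2\lambda\}&\le m(\Omega)+\frac1\lambda\int_{X\setminus\Omega}Q|v|\,dm+\frac{\|\mu\|_2^2}{\lambda^2}\\
&\le\frac4\lambda\int(|f|-\lambda/2)_+\,dm+\frac2{\lambda^2}\int\min(|f|,\lambda)^2\,dm .
\end{split}
\end{equation*}
Multiply by $\lambda^{p-1}$ and integrate over $\lambda>0$. Since $1<p<2$, the result is $\|A\Phi(u)\|_p\le C_p\|(A+\varepsilon)u\|_p$. It remains to let $\varepsilon\to0$.

(ii) For almost every $x$,
$$|P_t\Phi(u)(x)-\Phi(P_tu(x))|\le\int|u(y)-P_tu(x)|\,P_t(x,dy)\le\sigma_t(u)(x).$$
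Hence $|D_t\Phi(u)|\le|D_tu|+t^{-\alpha}\sigma_t(u)$, and Lemmas \ref{LP} and \ref{variance} give (\ref{chain}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{trunc}]
Let $\Psi_a(y)=(y-a)_+-(-a)_+$. Then
$$\Phi(y)=\Phi'(-\infty)\,y+\int_{\mathbb R}\Psi_a(y)\,\Phi''(da).$$
By Minkowski's inequality it suffices to prove (\ref{chain}) for $\Psi_a$, uniformly in $a$. We have
$$\Psi_a(u)-P_t\Psi_a(u)=\big[\Psi_a(u)-\Psi_a(P_tu)\big]-\delta^a_t(u),$$
so $|D_t\Psi_a(u)|\le|D_tu|+t^{-\alpha}\delta^a_t(u)$. Since $p<2$, we may use (\ref{lower}) with $r=p$. Lemma \ref{crossing} and (\ref{upper}) then give
\[
\|A\Psi_a(u)\|_p\le C\big(\|Du\|_{p,2}+\|Du\|_{p,\infty}\big)\le C\|Au\|_p .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We first find counterexamples on finite sets and then place them in a surface. As in the theory of Stieltjes and Krein, a \emph{string} is a finite set $E\subset\mathbb R$ with masses $m(y)>0$, $y\in E$. For $u:E\to\mathbb R$ let $\bar u$ be its continuous extension to $\mathbb R$ which is affine between consecutive points of $E$ and constant on the two outer half-lines. The operator $L$ of the string is defined by
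\begin{equation}\label{string}
-\bar u''=\sum_{y\in E}m(y)\,Lu(y)\,\delta_y ,
\end{equation}
where $\delta_y$ is the Dirac mass. Equivalently, $m(y)Lu(y)=\sum_z(u(y)-u(z))/|y-z|$, the sum being over the neighbours $z$ of $y$ in $E$. Thus $-L$ generates a symmetric Markov semigroup on $(E,m)$.

\begin{lemma}\label{insert}
Let $\alpha=1/p<1$, and let $a<b$ be consecutive points of a string $E$ with operator $L$. Add a point $y\in(a,b)$ of mass $\varepsilon$, and let $L_\varepsilon$ be the operator of the new string. Put
$$c=\frac1{y-a}+\frac1{b-y},\qquad \ell(u)=u(y)-\frac{(b-y)u(a)+(y-a)u(b)}{b-a}.$$
Then for every function $u$ on $E\cup\{y\}$,
$$\lim_{\varepsilon\to0}\|L_\varepsilon^\alpha u\|_p^p=\|L^\alpha(u|_E)\|_p^p+c\,|\ell(u)|^p .$$
\end{lemma}

\begin{proof}
We estimate vectors and matrices in the supremum norm. The operator $\Pi u=\ell(u)\mathbf 1_{\{y\}}$ is a projection of rank one, and $L_\varepsilon=\varepsilon^{-1}c\,\Pi+B$ with $B$ independent of $\varepsilon$. By perturbation of the simple eigenvalue $c$ of $c\,\Pi$, the matrix $L_\varepsilon$ has, for small $\varepsilon$, a simple eigenvalue $\lambda_\varepsilon=c/\varepsilon+O(1)$ with spectral projection $\Pi_\varepsilon=\Pi+O(\varepsilon)$. Both $(I-\Pi_\varepsilon)\Pi$ and $\Pi(I-\Pi_\varepsilon)$ are $O(\varepsilon)$. Therefore
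$$H_\varepsilon:=L_\varepsilon(I-\Pi_\varepsilon)=(I-\Pi_\varepsilon)(\varepsilon^{-1}c\,\Pi^2+B)(I-\Pi_\varepsilon)$$
converges to $H=(I-\Pi)B(I-\Pi)$. The functions $(I-\Pi)u$ and $u|_E$ have the same extension to $\mathbb R$. So (\ref{string}) shows that $(Hu)|_E=L(u|_E)$.

The matrices $I-e^{-tH_\varepsilon}=(I-e^{-tL_\varepsilon})(I-\Pi_\varepsilon)$ are $O(\min(t,1))$, uniformly in $\varepsilon$. By (\ref{sub}) and dominated convergence, $L_\varepsilon^\alpha(I-\Pi_\varepsilon)u$ converges to a vector whose restriction to $E$ is $L^\alpha(u|_E)$. The remaining part of $L_\varepsilon^\alpha u$ is
$$\lambda_\varepsilon^\alpha\Pi_\varepsilon u=(c/\varepsilon)^\alpha\ell(u)\mathbf 1_{\{y\}}+O(\varepsilon^{1-\alpha}).$$
The lemma follows, because $y$ has mass $\varepsilon$ and $\alpha p=1$.
\end{proof}

\begin{lemma}\label{finite}
Assume that $1/p\le\alpha<1$ and $(\alpha,p)\ne(1/2,2)$. For every $N$ there are a string with rational points and masses and a function $u$ on it such that
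$$\|u\|_p+\|L^\alpha u\|_p<1,\qquad\|L^\alpha|u|\|_p>N .$$
\end{lemma}

\begin{proof}
It suffices to show that the ratio $\|L^\alpha|u|\|_p/\|L^\alpha u\|_p$ is unbounded over all strings and all non-constant $u$. Indeed, multiplying the masses by a small number does not change this ratio and makes $\|u\|_p\le\|L^\alpha u\|_p$. We can then normalize $u$, and pass to rational data by continuity.

Let $\alpha p>1$. Take $E=\{-1,0,1\}$ with masses $1,\varepsilon,1$, where $\varepsilon\le1$, and $u(x)=x$. Then $Lu=u$, so $\|L^\alpha u\|_p=2^{1/p}$. On the other hand $|u|=1-\mathbf 1_{\{0\}}$, and $\mathbf 1_{\{0\}}-\varepsilon/(2+\varepsilon)$ is an eigenfunction with eigenvalue $1+2/\varepsilon$. Hence
$\|L^\alpha|u|\|_p\ge\frac23\,\varepsilon^{1/p}(2/\varepsilon)^\alpha$, which is unbounded as $\varepsilon\to0$.

Now let $\alpha p=1$ and $p\ne2$, and suppose that the ratio is bounded. Since $L^\alpha1=0$, on every string we then have
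\begin{equation}\label{false}
\|L^\alpha(u-\tfrac14)_+\|_p\le C\|L^\alpha u\|_p .
\end{equation}
Start from $\{0,1\}$ with unit masses, where $\|L^\alpha u\|_p^p=2^{2-p}|u(1)-u(0)|^p$. Let $y_k=1-k/(2n)$ for $0\le k\le n$, and let $y_{n+1}=1/4$. Add the points $y_1,\dots,y_{n+1}$ in this order, so that $y_k$ is inserted between $0$ and $y_{k-1}$. If $u(0)=0$, the corresponding term in Lemma \ref{insert} is
$$c\,|\ell(u)|^p=\frac{y_{k-1}y_k^{p-1}}{y_{k-1}-y_k}\Big|\frac{u(y_k)}{y_k}-\frac{u(y_{k-1})}{y_{k-1}}\Big|^p ,$$
and $4^{-p}\le y_{k-1}y_k^{p-1}\le1$. In (\ref{false}) let the masses of $y_{n+1},y_n,\dots,y_1$ tend to zero one after another. We obtain $\mathcal N((u-\frac14)_+)\le C'\mathcal N(u)$, where $C'$ does not depend on $n$ and
$$\mathcal N(u)=|u(1)|^p+\sum_{k=1}^{n+1}\frac1{y_{k-1}-y_k}\Big|\frac{u(y_k)}{y_k}-\frac{u(y_{k-1})}{y_{k-1}}\Big|^p .$$
If $p<2$, take $u(x)=x$. Then $\mathcal N(u)=1$, while $\mathcal N((u-\frac14)_+)\ge2\cdot8^{-p}n^{2-p}$. If $p>2$, take $u(x)=x\min(2-2x,1)$. Then $\mathcal N(u)=2n^{2-p}$, while the term $k=n+1$ gives $\mathcal N((u-\frac14)_+)\ge2^{2-p}$. In both cases we reach a contradiction as $n\to\infty$.
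\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
We equip the cylinder $\mathbb R\times(\mathbb R/\mathbb Z)$ with a metric $\rho(x)(dx^2+d\vartheta^2)$. The Riemannian measure is $\rho\,dx\,d\vartheta$, and $\mathcal Lf=-f''/\rho$ for functions of $x$ alone.

Fix even smooth functions $\varphi_n\ge0$ of integral one supported in $[-1/n,1/n]$. Consider a string $(E,m)$ with rational data and an integer $n$ such that $E\subset[-n+1,n-1]$. The associated \emph{block} is the interval $[-2n,2n]$ with the density
$$\rho(x)=n^{-2}+\sum_{y\in E}m(y)\varphi_n(x-y).$$
There are countably many blocks. We translate them so that they follow one another on $[1,\infty)$ with gaps of length one. We then extend $\rho$ to a smooth positive function on $\mathbb R$ equal to $1$ on $(-\infty,0]$. Each block has $\int\sqrt\rho\,dx\ge4$, so the metric is complete.

If $s\ge2$, take $u\in C_c^\infty$ depending only on $x$ and having a simple zero. The distribution $\mathcal L|u|$ is not a function, so $|u|\notin W^{2,p}_{\mathcal L}\supset W^{s,p}_{\mathcal L}$. From now on let $\alpha=s/2<1$.

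Fix a string with rational data and operator $L$. Fix also $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. In the coordinate of the block with parameter $n$ put
$$J_nu(x)=\chi(x/n)\,(\varphi_n*\bar u)(x),$$
and extend $J_nu$ by zero. These functions are uniformly bounded, and $J_nu=u(y)+O(1/n)$ on the support of $\varphi_n(\cdot-y)$. The part $n^{-2}$ of the density has total mass $4/n$. Hence, for $1<q<\infty$ and $u,v:E\to\mathbb R$,
\begin{equation}\label{norms}
\|J_nu\|_q\to\|u\|_q,\qquad\langle|J_nu|,J_nv\rangle\to\langle|u|,v\rangle .
\end{equation}
By (\ref{string}),
$$-(J_nu)''=\sum_{y\in E}m(y)Lu(y)\varphi_n(\cdot-y)+O(n^{-2}).$$
Thus $|\mathcal LJ_nu-J_nLu|\le C/n+Cn^{-2}/\rho$ on the block. The blocks of our string have bounded measure, and $\int(n^{-2}/\rho)^q\rho\,dx\le4/n$. So $\|\mathcal LJ_nu-J_nLu\|_q\to0$.

The functions on $E$ form a finite-dimensional space. Therefore the perturbation formula
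$$J_ne^{-tL}u-e^{-t\mathcal L}J_nu=\int_0^te^{-(t-\tau)\mathcal L}(\mathcal LJ_n-J_nL)e^{-\tau L}u\,d\tau$$
shows that the $L^q$ norm of the left-hand side is at most $\min(C,\eta_nt)$, where $\eta_n\to0$. By (\ref{sub}),
\begin{equation}\label{powers}
\|\mathcal L^\alpha J_nu-J_nL^\alpha u\|_q\to0 .
\end{equation}

Suppose that $W=W^{s,p}_{\mathcal L}$ is stable under $f\mapsto|f|$. By (\ref{norms}) and (\ref{powers}) we have $\|J_nu\|_W\to\|u\|_p+\|L^\alpha u\|_p$ and
$$\langle\mathcal L^\alpha|J_nu|,J_nv\rangle=\langle|J_nu|,\mathcal L^\alpha J_nv\rangle\to\langle L^\alpha|u|,v\rangle .$$
It follows that $\liminf_n\|\mathcal L^\alpha|J_nu|\|_p\ge\|L^\alpha|u|\|_p$. Lemma \ref{finite} now provides functions $f_j$, supported in distinct blocks, such that $\|f_j\|_W\le2^{-j}$ and $\||f_j|\|_W\ge j$. For every bounded sequence $a_j\ge0$,
$$\sum_ja_j|f_j|=\Big|\sum_ja_jf_j\Big|\in W .$$
So $(a_j)\mapsto\sum_ja_j|f_j|$ is a linear map from $\ell^\infty$ to $W$. It is continuous as a map into $L^p$, and hence bounded into $W$ by the closed graph theorem. This contradicts $\||f_j|\|_W\ge j$.
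\end{proof}

\section{Proof of the characterization by the Riesz transform}

\begin{proof}[Proof of Corollary \ref{riesz}]
We use the fact that on a complete manifold $C_c^\infty(M)$ is a core for $L$, and hence for $L^{1/2}$, in $L^q$ for $1<q<\infty$, see \cite{Str2}.

Assume (\ref{chain}) with $s=1$, and let $u,\psi\in C_c^\infty(M)$ be real. The real and imaginary parts of $\Phi_n(y)=(e^{iny}-1)/n$ are normal contractions. Let $U_n$ be multiplication by $e^{inu}$ and let $H_n=n^{-2}U_n^*LU_n$. For every $\phi\in C_c^\infty(M)$ we have $H_n\phi\to|\nabla u|^2\phi$ in $L^2$. Convergence of self-adjoint operators on a common core implies strong convergence of their bounded continuous functions \cite[Theorems VIII.20 and VIII.25]{RS}. Hence
$$H_n^{1/2}\psi=H_n^{1/2}(I+H_n)^{-1}(I+H_n)\psi\to|\nabla u|\psi\quad\text{in }L^2 .$$
The functions $1-e^{-inu}$ are bounded in $L^2$, so
\begin{equation*}
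\begin{split}
\langle L^{1/2}\Phi_n(u),U_n\psi\rangle&=\langle1-e^{-inu},H_n^{1/2}\psi\rangle\\
&=\int(1-e^{-inu})|\nabla u|\psi\,dm+o(1).
\end{split}
\end{equation*}
By the coarea formula and the Riemann--Lebesgue lemma, the right-hand side tends to $\int|\nabla u|\psi\,dm$. The left-hand side is at most $2C\|L^{1/2}u\|_p\|\psi\|_{p'}$ in absolute value. This proves (\ref{Rp}).

For the converse we may assume that $p>2$, by Theorem \ref{main}. That theorem and the first part of the proof give (\ref{Rp}) with the exponent $p'$. By the usual duality argument (see \cite{CD}), this implies $\|L^{1/2}w\|_p\le C\|\nabla w\|_p$ for $w\in C_c^\infty(M)$. If (\ref{Rp}) also holds with the exponent $p$, then for $u\in C_c^\infty(M)$ and smooth normal contractions $\Phi$ we get
$$\|L^{1/2}\Phi(u)\|_p\le C\|\nabla\Phi(u)\|_p\le C\|\nabla u\|_p\le C'\|L^{1/2}u\|_p .$$
Approximation and (\ref{lsc}) extend this to all normal contractions and all $u\in W^{1,p}_L$.
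\end{proof}

\end{document}
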